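\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
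\newcommand{\sT}{\mathsf T}
\newcommand{\sW}{\mathsf W}
\newcommand{\sN}{\mathsf N}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sS}{\mathsf S}
\newcommand{\Pd}{\Psi^{\downarrow}}
\newcommand{\Pu}{\Psi^{\uparrow}}
\newcommand{\uR}{\underline R}

\title[Torus decompositions along the Einstein flow]
{Torus decompositions and the reduced Hamiltonian along the Einstein flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct future geodesically complete solutions of the vacuum Einstein equations on every closed oriented three-manifold which is glued from hyperbolic pieces along tori, with arbitrary gluing maps. The solutions are foliated by hypersurfaces of constant mean curvature. After rescaling, these converge to the hyperbolic pieces and collapse along the tori. The reduced Hamiltonian of Fischer and Moncrief decreases to its infimum, which is not attained on these manifolds.

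We obtain the solutions by joining Milne-like spacetimes with Gowdy necks modelled on the double cusp of Reiris. The main step is to sum an infinite sequence of gravitational echoes between the pieces.
\end{abstract}

\maketitle

\section{Introduction}

The reduced Hamiltonian is a monotone quantity for the vacuum Einstein equations in constant mean curvature (CMC) gauge. It was found by Fischer and Moncrief \cite{FM1,FM2} for closed Cauchy surfaces, where it is the volume of a slice rescaled by its mean curvature. Dahl, Kr\"oncke and McCormick \cite{DKM2} showed that on asymptotically Poincar\'e--Einstein slices its place is taken by their volume-renormalized mass \cite{DKM1}. In both settings the quantity is non-increasing, and it is constant only on the Milne-like spacetimes $-dt^2+t^2\mathring g$ with $\mathring g$ Einstein. This leaves the question of where the evolution takes it. On a closed three-manifold the infimum is the volume of the hyperbolic part of the geometric decomposition. Fischer and Moncrief \cite{FM1} and Anderson \cite{And} proposed that an expanding solution approaches this infimum by carrying out the decomposition. In this article we show that this does happen, for suitable initial data, on every manifold whose pieces are all hyperbolic.

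The general results in this direction are conditional. Anderson \cite{And}, Reiris \cite{Rei} and Lott \cite{Lott} assume that a solution exists for all time with scale-invariant bounds on its curvature, and deduce that the rescaled slices split into hyperbolic and collapsed parts. Global existence has been proved near Milne-like spacetimes \cite{AM} and in symmetry classes, see for example \cite{CBM}. To our knowledge, all closed three-manifolds previously known to carry a future complete vacuum solution admit one of Thurston's geometries, so that there is nothing to decompose. Reiris \cite{Rei} found an explicit solution on $\R\times\mathbb T^2$, the \emph{double cusp}, and proposed it as the model for the region between two hyperbolic pieces. Its stability under symmetric perturbations was studied by Bellati and Reiris \cite{BR}. We show that it occurs in solutions on closed manifolds.

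The construction can be pictured as follows. Over each piece we place the flat Milne-like spacetime, and at each torus we insert a double cusp. If the two adjacent cusps have different conformal shapes, this neck sends a gravitational wave into the pieces. The wave decays more slowly than the rate $t^{-1}$ of free waves, so it cannot be removed by solving backwards from infinity. Each piece reflects it into all of its cusps, the necks return it, and so on. The decay rates of successive echoes accumulate at $t^{-1}$, so they cannot be treated one at a time either. However, the necks grow, and a wave leaving a piece at time $t$ returns no earlier than about $t^2$. We use this delay to sum all echoes by a contraction argument. The remaining error decays faster than $t^{-1}$ and can be solved away to all orders. The last step, correcting an approximate solution from infinity, is a known device which has been used for instance in \cite{DHR,Hin}.

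Our main results are the following. In each of them $M$ is a closed oriented three-manifold which is cut by a nonempty family of tori into a complete hyperbolic manifold $(X,\mathring g)$ of finite volume.

\begin{introthm}[Theorem \ref{thm-exist}]
There is a smooth, globally hyperbolic and future causally geodesically complete solution of the vacuum Einstein equations with Cauchy surface $M$.
\end{introthm}

\begin{introthm}[Theorem \ref{thm-geom}]
The future of this solution is foliated by CMC hypersurfaces $\Sigma_t$ of mean curvature $-3/t$, and its curvature is $O(t^{-2})$. The metrics on $\Sigma_t$, rescaled by $t^{-2}$, converge to $\mathring g$ on compact subsets of $X$ and collapse along the tori.
\end{introthm}

\begin{introthm}[Theorem \ref{thm-ham}]
Along this solution the reduced Hamiltonian decreases to its infimum over all CMC vacuum data on $M$. The infimum is not attained.
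\end{introthm}

No symmetry of $X$ and no condition on the gluing maps is assumed. We do not treat Seifert fibred pieces, and we do not claim that the solutions are stable.

Section \ref{sec-prelim} fixes notation and collects some known facts. In Section \ref{sec-pieces} we solve the linearized equations on the hyperbolic pieces. Section \ref{sec-necks} is devoted to the necks and to the summation of the echoes. The spacetime is assembled in Section \ref{sec-construction}, and its CMC foliation is studied in Section \ref{sec-cmc}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Manifolds glued from hyperbolic pieces}

\begin{defn}
A closed connected oriented three-manifold $M$ is \emph{glued from hyperbolic pieces} if it contains a nonempty finite family of disjoint embedded tori whose complement $X$ carries a complete hyperbolic metric $\mathring g$ of finite volume.
\end{defn}

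We fix such a manifold. Each torus $\mathbb T=\R^2/\mathbb Z^2$ is adjacent to two cusps of $X$, which we call left and right. Every diffeomorphism of $\mathbb T$ is isotopic to an affine one. We can therefore identify both cusps with $[0,\infty)\times\mathbb T$ in such a way that
\[
\mathring g=d\rho^2+e^{-2\rho}G_*,
\]
where $G_*$ is a translation invariant metric on $\mathbb T$ of a fixed small area. The space $\mathcal T$ of such metrics, equipped with $|dG|^2=\frac12\tr(G^{-1}dG)^2$, is a hyperbolic plane. The two cusps define points $G_L,G_R\in\mathcal T$.

We identify $E\in T_{G_*}\mathcal T$ with the trace-free tensor $e^{-2\rho}E$ on the cusp, which has constant norm, and call such tensors \emph{polarizations}. We set $\rho=0$ outside the cusps and fix a cutoff function $\chi(\rho)$ which vanishes for $\rho\le\frac12$ and equals $1$ for $\rho\ge1$.

The Milne-like metric over $X$ is
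\[
\eta=-dt^2+t^2\mathring g=e^{2T}(-dT^2+\mathring g),\qquad T=\log t .
\]
In a cusp we use the null coordinates $u=te^{-\rho}$ and $v=te^{\rho}$, in which $\eta=-du\,dv+u^2G_*$.

\subsection{The reduced Hamiltonian}

Let $\Sigma_t\cong M$ be an expanding CMC foliation of a vacuum spacetime. With the conventions of \cite{DKM2}, it is parametrized so that $\Sigma_t$ has mean curvature $-3/t$. Up to a constant factor, the reduced Hamiltonian is
\[
\mathcal H_{red}=t^{-3}\vol(\Sigma_t).
\]
We use two facts about it.
\begin{enumerate}
\item[(H1)] $\mathcal H_{red}$ is non-increasing. If it is constant on an interval, then the slices are hyperbolic \cite{FM2}.
\item[(H2)] Every metric $g$ on $M$ with $\scal_g\ge-6$ satisfies $\vol(M,g)\ge\vol(X,\mathring g)$. This is a consequence of Perelman's work, see \cite[Section~93]{KL}.
\end{enumerate}
By the Hamiltonian constraint, (H2) gives $\mathcal H_{red}\ge\vol(X,\mathring g)$.

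\subsection{Function spaces}

Tensors on $\R\times X$ are measured and differentiated with the product metric $dT^2+\mathring g$. A tensor is \emph{spatial} if it has no $dT$ components. It is \emph{TT} if it is spatial, trace-free and divergence-free on each slice.

\begin{defn}
In the following, all objects are smooth and the estimates are required for all $j,N\ge0$ and $\epsilon>0$, with constants depending on these.
\begin{itemize}
\item $\cO(b)$ consists of functions of one variable, defined for large $x$, with $|F^{(j)}(x)|\le Ce^{(b+\epsilon)x}$.
\item $\cS^a$ consists of tensors, defined for large $T$, with $|\nabla^jk|\le Ce^{-(a-\epsilon)T-N\rho}$. We put $\cS^\infty=\bigcap_a\cS^a$.
\item $\cM^a$ consists of tensors, defined for large $T$ on the zone $\mathcal Z=\{\rho\le T/20\}$, with $|\nabla^jk|\le Ce^{-(a-\epsilon)T+C\rho}$.
\end{itemize}
We also write $\cH_b=e^{bx}H^1(\R)$ and $\cH_b^\infty=\bigcap_j e^{bx}H^j(\R)\subset\cO(b)$.
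\end{defn}

Cutting off an element of $\cS^a$ in the region $T/40\le\rho\le T/20$ changes it by an element of $\cS^\infty$. We do this without comment, so that $\cM^a\cdot\cS^b\subset\cS^{a+b}$.

\begin{lem}\label{lem-average}
Let $\gamma$ be a spatial trace-free symmetric $2$-tensor with $\dive\gamma\in\cS^a$ and $\|\p_T^i\gamma\|_{H^j(X)}\le Ce^{-(a-\epsilon)T}$ for all $i,j,\epsilon$. Then $|\nabla^j\gamma|\le Ce^{-(a-\epsilon)T+\rho}$. Moreover $\gamma-\chi\gamma^{\rm pol}\in\cS^a$, where $\gamma^{\rm pol}$ is the polarization part of the average $\bar\gamma$ of $\gamma$ under the translations of the cusp tori.
\end{lem}

\begin{proof}
A unit ball in the universal cover projects to depth $\rho$ with multiplicity $O(e^{2\rho})$, so the pointwise bound follows from the Sobolev inequality there. The translation fields and all their derivatives are $O(e^{-\rho})$. Each Lie derivative along them thus gains a factor $e^{-\rho}$, and the Poincar\'e inequality on $\mathbb T$ gives $\gamma-\chi\bar\gamma\in\cS^a$.

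In the natural orthonormal frame, the remaining components of $\bar\gamma$ are determined by $z=\bar\gamma(\p_\rho,\cdot)$, and $\dive\bar\gamma=\p_\rho z-3z$. Since $z$ grows at most like $e^\rho$, we have $z=-\int_\rho^\infty e^{3(\rho-\rho')}\dive\bar\gamma\,d\rho'$, which is in $\cS^a$.
\end{proof}

\section{Linear Theory on the Hyperbolic Pieces}\label{sec-pieces}

We define
\[
\cL k=D\ric_\eta(t^2k),\qquad \cB f=t^2\dive_\eta\big(f-\tfrac12(\tr_\eta f)\eta\big).
\]
These operators have parallel coefficients, and $\cB\cL=0$ by the Bianchi identity. For spatial $\gamma$, linearizing the Gauss, Codazzi and Riccati equations gives
\begin{equation}\label{eq-constraints}
(\cL\gamma)_{TT}=-\tfrac12\p_T(\p_T+1)\tr\gamma,\qquad
(\cL\gamma)_{Ti}=\tfrac12\p_T(\dive\gamma-d\tr\gamma)_i ,
\end{equation}
and a direct computation gives
\begin{equation}\label{eq-bianchi}
\cB\gamma=-\tfrac12(\p_T\tr\gamma)\,dT+\dive\gamma-\tfrac12d\tr\gamma .
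\end{equation}
Here trace, divergence and $d$ refer to $(X,\mathring g)$. If $\gamma$ is TT, then
\begin{equation}\label{eq-TTwave}
2e^T\cL\gamma=(\p_T^2+L)(e^T\gamma),\qquad L=\nabla^*\nabla-3 .
\end{equation}
The operator $L$ is self-adjoint and nonnegative on trace-free tensors, because of Koiso's identity \cite{Koi}
\[
\|\nabla\gamma\|^2=\tfrac12\|d^\nabla\gamma\|^2+\|\dive\gamma\|^2+3\|\gamma\|^2 .
\]
It preserves TT tensors since $\dive L=(\nabla^*\nabla+1)\dive$.

\subsection{Reduction to TT tensors}

\begin{lem}\label{lem-reduce}
Let $f\in\cS^a$ be a symmetric $2$-tensor with $\cB f\in\cS^b$, where $b\ge a>0$. Then there are a spatial $\gamma\in\cS^a$ and a TT tensor $F\in\cS^a$ such that $f+\cL\gamma-F\in\cS^b$.
\end{lem}

\begin{proof}
We first show that any function and spatial one-form in $\cS^a$ are the trace and the divergence of a spatial tensor in $\cS^a$. After subtracting a multiple of $\mathring g$ we may assume that the trace is zero. The conformal Killing operator $\mathcal D W=\operatorname{sym}\nabla W-\frac13(\dive W)\mathring g$ satisfies
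\[
\|\mathcal DW\|^2=\tfrac12\|\nabla W\|^2+\tfrac16\|\dive W\|^2+\|W\|^2 .
\]
Hence $\dive\mathcal D\colon H^{j+2}\to H^j$ is invertible for all $j\geq0$. The average of $\mathcal DW$ is $\mathcal D\overline W$, which has no polarization part. So $\mathcal DW\in\cS^a$ by Lemma \ref{lem-average}.

The operators $\p_T$ and $\p_T+1$ map $\cS^a$ onto itself, as one sees by integrating from infinity or from a fixed time according to the value of $a$. By \eqref{eq-constraints} we can therefore choose the trace and the divergence of $\gamma\in\cS^a$ so that $f_1=f+\cL\gamma$ is spatial. Since $\cB f_1=\cB f$, equation \eqref{eq-bianchi} shows that $\tr f_1$ and $\dive f_1$ lie in $\cS^b$. Subtracting a tensor in $\cS^b$ with this trace and divergence leaves $F$.
\end{proof}

\subsection{Waves in the cusps}

For a polarization valued function $\Psi(\rho)$ one has $L(e^\rho\Psi)=-e^\rho\Psi''$. Given functions $\Pd,\Pu$ with values in $T_{G_*}\mathcal T$, one pair for each cusp, we put
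\[
\sW(\Pd,\Pu)=\chi(\rho)\,u^{-1}\big(\Pd(\log u)+\Pu(\log v)\big).
\]
This tensor is TT, and $\cL\sW=0$ for $\rho\ge1$ by \eqref{eq-TTwave}. The wave with profile $\Pd$ descends the cusp and the wave with profile $\Pu$ ascends it.

\begin{prop}\label{prop-waves}
Let $F\in\cS^a$ be TT.
\begin{enumerate}
\item[(i)] If $a>1$, there are $\Pu\in\cO(1-a)$ and a spatial $\gamma\in\cS^a$ such that $\cL(\gamma+\sW(0,\Pu))=F$ for large $T$.
\item[(ii)] Let $0<s<1$ and $a>1-s$. There are $\Psi_F\in\cH^\infty_s$ and a bounded translation invariant operator $\sS$ on $\cH_s$ with the following property. For every $\Pu\in\cH_s^\infty$ there is a spatial $\gamma\in\cS^{1-s}$ such that
\[
\cL\big(\gamma+\sW(\Psi_F+\sS\Pu,\Pu)\big)=F\qquad\text{for large }T.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We extend $F$ to $\R\times X$ by cutting it off in time. Suppose that $e^TF=O(e^{bT-N\rho})$ on $\R\times X$ for all $N$, with all derivatives, where $b\ne0$. Put
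\begin{equation}\label{eq-duhamel}
\psi(T)=2\int_{\pm\infty}^T\frac{\sin((T-T')\sqrt L)}{\sqrt L}\,e^{T'}F(T')\,dT',
\end{equation}
with lower limit $+\infty$ if $b<0$ and $-\infty$ if $b>0$. The kernel has norm at most $C(1+|T-T'|)$ from $H^j$ to $H^{j+1}$. So $\psi$ is TT, all its Sobolev norms are $O(e^{bT})$, and $\cL(e^{-T}\psi)=F$.

By Lemma \ref{lem-average}, $e^{-T}\psi$ agrees modulo $\cS^{1-b}$ with $\chi u^{-1}\Psi(T,\rho)$. Here $\Psi$ and its derivatives are $O(e^{bT})$, and $J=\Psi_{TT}-\Psi_{\rho\rho}$ is $O(e^{bT-N\rho})$. The function
\[
\Psi_0(T,\rho)=-\frac12\int_\rho^\infty\int_{|T'-T|\le\rho'-\rho}J\,dT'\,d\rho'
\]
solves the same equation and is $O(e^{bT-N\rho})$. Hence $\Psi-\Psi_0=A(T-\rho)+B(T+\rho)$.

If $b<0$, letting $T\to\infty$ with $T-\rho$ fixed shows that $A'=0$, so only an ascending wave is present. Taking $b=1-a+\epsilon$ proves (i). If $b>0$, letting $T\to-\infty$ with $T+\rho$ fixed shows that $B'=0$, so only a descending wave is present.

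For (ii), let $\Psi_F$ be the descending profile produced by $F$. It lies in $\cH_s^\infty$ since we may take $b$ on either side of $s$. Let $\sS\Pu$ be the descending profile produced by the source $-\cL\sW(0,\Pu)$, with $b=s$. It remains to bound $\sS$. This source is TT and supported in $\frac12\le\rho\le1$, and $e^T$ times it is bounded by $C(|\Pu|+|(\Pu)'|)$. Young's inequality in \eqref{eq-duhamel} therefore bounds $e^{-sT}\psi$ in $H^1(\R\times X)$ by $C\|\Pu\|_{\cH_s}$. For $1\le\rho\le2$ we have $\Psi_0=0$, so that $\psi^{\rm pol}=e^\rho(\sS\Pu)(T-\rho)$ there. The bound follows.
\end{proof}

\section{Gowdy Necks}\label{sec-necks}

\subsection{The double cusp}

Consider Gowdy metrics
\[
h=-\Omega^2dU\,dV+R\,G,\qquad R=U+V,
\]
where $\Omega>0$ and $G\in\mathcal T$ are functions of $U,V>0$. We write $\xi=\log U$, $\zeta=\log V$ and $\uR=\min\{U,V\}$. In this section, estimates $O(\cdot)$ hold together with all derivatives in $\xi$ and $\zeta$.

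It is standard that $h$ is Ricci flat if and only if $G$ solves the wave map equation $\nabla_U(RG_V)+\nabla_V(RG_U)=0$ and
\begin{equation}\label{eq-Omega}
\p_U\log(\Omega^2\sqrt R)=\tfrac12R|G_U|^2,\qquad
\p_V\log(\Omega^2\sqrt R)=\tfrac12R|G_V|^2 .
\end{equation}
The wave map equation is the integrability condition for \eqref{eq-Omega}.

For each torus we choose Fermi coordinates $(P,Q)$ on $\mathcal T$ in which $G_L=(0,0)$ and $G_R=(\ell\pi/2,0)$ with $\ell\ge0$, and we write $e_1=\p_P$. The metric of $\mathcal T$ is $\cosh^2Q\,dP^2+dQ^2$. With $\Box f=f_{\xi\zeta}+(Vf_\xi+Uf_\zeta)/2R$, the wave map equation reads
\begin{equation}\label{eq-wavemap}
\Box P+\tanh Q\,(P_\xi Q_\zeta+P_\zeta Q_\xi)=0,\qquad
\Box Q-\sinh Q\cosh Q\,P_\xi P_\zeta=0 .
\end{equation}
We put
\[
c=\frac{\ell^2}8,\qquad q=\frac1{2(1+c)}\in(0,\tfrac12].
\]
The \emph{double cusp} $h_0$ of \cite{Rei} is the solution
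\[
P_0=\ell\arctan\sqrt{V/U},\qquad Q_0=0,\qquad \Omega_0^2=\tfrac{1+c}2(UV)^cR^{-1/2-c}.
\]
It satisfies $\p_\zeta P_0=-\p_\xi P_0=\ell\sqrt{UV}/2R$.

The left cusp is attached in the region $V\ll U$. Everything we say about it also holds for the right cusp, after exchanging $U$ with $V$ and $P$ with $\ell\pi/2-P$. Substituting $U=u^2$ and $V=v^{2q}$ gives
\[
h_0=-(1+V/U)^{-1/2-c}\,du\,dv+(u^2+V)G_0 .
\]
Thus $k_0=t^{-2}(h_0-\eta)$ lies in $\cM^{1-q}$ if $\ell>0$, and in $\cM^1$ if $\ell=0$.

We now fix $s\in(0,\frac12)$ such that $s>q$ for all tori with $\ell>0$. Then $k_0\in\cM^{a_*}$ in all cusps, for some $a_*\in(1-s,1]$.

\subsection{Linear waves in the neck}

Writing $(P,Q)=(P_0,0)+R^{-1/2}\psi$ turns \eqref{eq-wavemap} into
\begin{equation}\label{eq-psi}
\psi_{\xi\zeta}+\Lambda\psi=N(\psi),\qquad
\Lambda=\frac{UV}{4R^2}\begin{pmatrix}1&0\\0&1+\ell^2\end{pmatrix}.
\end{equation}
Here $R^{-1/2}N(\psi)$ is a smooth expression in $R^{-1/2}\psi$ and its first derivatives which vanishes to second order and has coefficients $O(1)$. Note that $\Lambda=O(\uR/R)$.

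The Riemann function of $\p_U\p_V+\lambda R^{-2}$, for a constant $\lambda>0$, is $f(z)$. Here
\[
z=\frac{(U-U')(V-V')}{(U+V)(U'+V')},
\]
and $f$ is the regular solution of $z(1+z)f''+(1+2z)f'+\lambda f=0$ with $f(0)=1$. For $z\ge0$ the quantity $\lambda f^2+z(1+z)(f')^2$ is non-increasing, so $|f|\le1$. Consequently the retarded and advanced solutions of $\phi_{\xi\zeta}+\Lambda\phi=F$ satisfy
\begin{equation}\label{eq-riemann}
|\phi(\xi,\zeta)|\le C\iint|F|\,d\xi'\,d\zeta',
\end{equation}
with the integral taken over the past or the future quadrant of $(\xi,\zeta)$, respectively. Derivatives of $\phi$ are estimated by integrating the equation along characteristics, which gains one derivative over $F$.

\begin{lem}\label{lem-neckwave}
Given descending profiles $\Pd_L,\Pd_R\in\cH_s^\infty$ at the two cusps, there is a solution of $\psi_{\xi\zeta}+\Lambda\psi=0$ of the form
\[
\psi_1=\Pd_L(\xi/2)+\Pd_R(\zeta/2)+O(\uR^{s/2}).
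\]
For $V\le U$ it satisfies
\begin{equation}\label{eq-psi1}
\psi_1=\Pd_L(\xi/2)+\Phi_1(\zeta)+O(VU^{s/2-1}),
\end{equation}
and the map $(\Pd_L,\Pd_R)\mapsto\Phi_1$ is bounded from $\cH_s$ to $\cH_{s/2}$.
\end{lem}

\begin{proof}
Let $\phi$ be the retarded solution with source $-\Lambda(\Pd_L(\xi/2)+\Pd_R(\zeta/2))$, and let $\psi_1$ be the sum of $\phi$ and the two profiles. The source is $O(\uR R^{s/2-1})$, so $\phi=O(\uR^{s/2})$ by \eqref{eq-riemann}. For $V\le U$ we get
\[
\phi_\xi=-\int_{-\infty}^\zeta\Lambda\psi_1\,d\zeta'=O(VU^{s/2-1}).
\]
Hence $\phi$ has a limit $\phi_\infty(\zeta)$ as $\xi\to\infty$, and \eqref{eq-psi1} holds with $\Phi_1=\Pd_R(\zeta/2)+\phi_\infty$. By \eqref{eq-riemann},
\[
|\phi_\infty(\zeta)|\le C\int_\R\min\{1,e^{\zeta-\xi'}\}|\Pd_L(\xi'/2)|\,d\xi'+C\int_{-\infty}^\zeta|\Pd_R(\zeta'/2)|\,d\zeta'.
\]
Both terms are convolutions which are bounded on $e^{s\zeta/2}L^2$. The construction commutes with simultaneous translations of $\xi$ and $\zeta$, so the same bound holds for derivatives.
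\end{proof}

The function $\Phi_1$ describes the wave leaving the neck in terms of $V$, whereas the hyperbolic piece sees it as a function of $v$. The relation between $V$ and $v$ depends on the wave itself. We will see that an ascending profile $\Pu$ requires $V=Y(v)$, where
\begin{equation}\label{eq-Y}
Y_{vv}=-\tfrac12|Z_v|^2,\qquad Z(v)=\ell v^qe_1+\Pu(\log v),
\end{equation}
and that it corresponds to the function $\Phi$ defined by
\begin{equation}\label{eq-Phi}
\Phi(\log Y(v))=Z(v)-\ell\sqrt{Y(v)}\,e_1 .
\end{equation}
For $\Pu=0$ these equations are solved by $Y=v^{2q}$ and $\Phi=0$.

We linearize at this solution and write $x=\log v$. For $\Pu\in\cH_{qs}$, let $\dot Y\in\cH_{q+qs}$ be the unique solution of
\[
\p_x(\p_x-1)\dot Y=-\ell q\,e^{qx}\p_x\langle\Pu,e_1\rangle .
\]
The linearization of \eqref{eq-Phi} is then $\Phi(2qx)=\sJ\Pu(x)$, where
\[
\sJ\Pu=\Pu-\tfrac\ell2e^{-qx}\dot Ye_1 .
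\]
The operator $\sJ$ is the identity on the second component. Since $\ell^2q/2=2-4q$, on the first component it multiplies $e^{\lambda x}$ by
\[
\frac{(\lambda-q)(\lambda+1-q)}{(\lambda+q)(\lambda+q-1)} .
\]
This function has no zeros or poles on the line $\operatorname{Re}\lambda=qs$, so $\sJ$ is invertible on $\cH_{qs}$. We define the \emph{echo} of a collection $\Pd$ of descending profiles by
\[
\sN\Pd=\sJ^{-1}\big[\Phi_1(2q\,\cdot)\big]
\]
at each cusp. The operator $\sN$ is bounded from $\cH_s$ to $\cH_{qs}$, and $\p_x\sN=q\,\sN\p_x$.

\subsection{Summing the echoes}

\begin{prop}\label{prop-echo}
Let $F\in\cS^{a_*}$ be TT. There are $\Pd\in\cH_s^\infty$ and a spatial $\gamma\in\cS^{1-s}$ such that $\cL(\gamma+\sW(\Pd,\sN\Pd))=F$ for large $T$.
\end{prop}

\begin{proof}
Let $\chi_0(x)=\chi(x-x_0)$. Since $q\le\frac12$, multiplication by $\chi_0$ maps $\cH_{qs}$ to $\cH_s$ with norm $O(e^{-sx_0/2})$. For large $x_0$ the operator $\sS\chi_0\sN$ is therefore a contraction on $\cH_s$, and the equation
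\[
\Pd=\Psi_F+\sS(\chi_0\sN\Pd)
\]
is solved by a Neumann series. Commuting with $\p_x^j$ reproduces the operator with the factor $q^j\le1$ at each cusp, up to terms of lower order. It is thus also a contraction in the norms $\sum_{i\le j}\epsilon_j^i\|\p_x^i\Psi\|_{\cH_s}$ for small $\epsilon_j>0$. Hence $\Pd\in\cH^\infty_s$. Now apply Proposition \ref{prop-waves}(ii) with $\Pu=\chi_0\sN\Pd$, which equals $\sN\Pd$ for large $x$.
\end{proof}

\subsection{Nonlinear necks}

In this subsection $\Pd\in\cH_s^\infty$ is fixed. Functions of $v$ are regarded as functions of $\log v$ when we use the classes $\cO(b)$.

\begin{defn}
Let $0<\nu\le\frac12-s$. \emph{Neck data of margin $\nu$} consist of a pair $(\Pu,Y)$ for each cusp which satisfies \eqref{eq-Y} and
\[
\Pu-\sN\Pd\in\cO(-\nu),\qquad Y-v^{2q}\in\cO(q+qs).
\]
\end{defn}

The operator $v^2\p_v^2=\p_x(\p_x-1)$ maps each $\cO(b)$ onto itself. So every such $\Pu$ has a corresponding $Y$. If $\Pu$ is changed by an element of $\cO(1-a)$ with $a>1$, then \eqref{eq-Y} can be restored by changing $Y$ by an element of $\cO(1-a+q)$.

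\begin{prop}\label{prop-neck}
Neck data of margin $\nu$ determine, for each torus, a Ricci flat Gowdy metric $h_N$ on a region $\{\uR\ge R_0\}$ with the following properties.
\begin{enumerate}
\item[(i)] The functions $P-P_0$, $Q$ and $\log(\Omega/\Omega_0)$ are $O(\uR^{-1/4})$.
\item[(ii)] In the coordinates $U=u^2$, $V=Y(v)$, the tensor $k=t^{-2}(h_N-\eta)$ lies in $\cM^{1-s}$ and tends to zero uniformly on $\mathcal Z$, with all derivatives. It satisfies
\[
\chi(k-k_0)-\sW(\Pd,\Pu)\in\cM^{1+\nu/4}.
\]
\item[(iii)] Suppose two sets of neck data of margin $\nu$ differ by $\delta\Pu\in\cO(1-a)$ and $\delta Y\in\cO(1-a+q)$, where $a\ge1+\nu$. Then the difference $\delta k$ of the corresponding tensors satisfies
\[
\chi\,\delta k-\sW(0,\delta\Pu)\in\cM^{a+\nu/4}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We write $\delta$ for the difference of the quantities associated with the two sets of data in (iii). Exponents involving $a$ are understood up to an arbitrarily small loss.

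\emph{Step 1: the radiation field.} Define $\Phi$ by \eqref{eq-Phi} and let $\Theta=\Phi-\Phi_1$. Let $\dot Y$ be the function associated with $\sN\Pd$. Subtracting the equations for $Y$ and $\dot Y$ gives
\[
Y-v^{2q}-\dot Y\in\cO(\max\{2qs,\,q-\nu\}).
\]
Expanding the square root in \eqref{eq-Phi}, we find
\[
\Phi(\log Y)-\Phi_1(2q\log v)\in\cO(\max\{2qs-q,\,-\nu\}).
\]
Since $\log Y-2q\log v\in\cO(qs-q)$, we may replace $2q\log v$ by $\log Y$ here. It follows that $\Theta\in\cO(-\nu)$ as a function of $\zeta$.

At fixed $\zeta$ we have $\delta\log v=O(v^{1-a-q})$, while $Z=O(v^q)$. Hence $\delta\Theta=O(v^{1-a})=O(V^{-\mu'})$, where $\mu'=(a-1)/2q\ge\nu$.

\emph{Step 2: the wave map.} We look for a solution of \eqref{eq-psi} of the form
\[
\psi=\psi_1+\Theta_L(\zeta)+\Theta_R(\xi)+\phi,
\]
where $\phi$ is the advanced solution of
\begin{equation}\label{eq-phi}
\phi_{\xi\zeta}+\Lambda\phi=-\Lambda(\Theta_L+\Theta_R)+N(\psi).
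\end{equation}
For $\mu>\nu/2$ we use the weight $w_\mu=\uR^{-\mu}(\uR/R)^{\nu/2}$. Splitting the integral at $\xi=\zeta$ shows that
\[
\int_\xi^\infty w_\mu\,d\xi'+\int_\zeta^\infty w_\mu\,d\zeta'\le Cw_\mu .
\]
By \eqref{eq-riemann}, the advanced solution operator therefore maps $w_\mu C^0$ to $w_\mu C^1$.

Take $\mu\in(\nu/2,\nu)$. The first term on the right of \eqref{eq-phi} is $O(w_\mu)$. As $\psi=O(R^{s/2})$, we also have $N(\psi)=O(R^{s-1/2})=O(w_\mu)$, and the linearization of $N$ has coefficients $O(R^{-1/4})$. For large $R_0$, the contraction principle gives a unique solution $\phi\in w_\mu C^1$ on $\{\uR\ge R_0\}$. In the differentiated equations the highest derivatives occur linearly, with the same small coefficients. So the iteration converges in every space $w_\mu C^j$, and $\phi=O(w_\mu)$.

The difference $\delta\phi$, taken at fixed $(\xi,\zeta)$, solves a linear equation of the same type. Its source is $O\big((\uR/R+R^{-1/4})\uR^{-\mu'}\big)=O(w_{\mu'})$. We can solve this equation with the weight $w_{\mu'}$, and by uniqueness we conclude that $\delta\phi=O(w_{\mu'})$.

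\emph{Step 3: the conformal factor.} By Lemma \ref{lem-neckwave} and Step 2 we have $\p_\zeta(R^{-1/2}\psi)=O(R^{-1/2}V^{s/2})$. Moreover $\p_\zeta P_0=O(\sqrt{V/R})$ and $Q=O(R^{(s-1)/2})$. Thus \eqref{eq-Omega} gives
\[
\p_\zeta\log(\Omega/\Omega_0)=O(V^{(s-1)/2}),
\]
and likewise for $\p_\xi$ with $U$ in place of $V$. We choose the constant of integration so that $\log(\Omega/\Omega_0)=O(\uR^{(s-1)/2})$. This defines $h_N$ and proves (i).

In the coordinates of (ii),
\begin{equation}\label{eq-collar}
h_N=-e^\omega du\,dv+(u^2+Y)G,\qquad e^\omega=2u\,\Omega^2Y_v .
\end{equation}
By \eqref{eq-Omega} we have $\omega_\xi=V/2R+R|G_\xi|^2/2U$. This is integrable, so $\omega$ has a limit $\omega_\infty(v)$ as $U\to\infty$. In this limit $\sqrt R\,G_v\to Z_v$, by \eqref{eq-psi1} and \eqref{eq-Phi}. The second equation in \eqref{eq-Omega} then gives
\[
\p_v\omega_\infty=\frac{\frac12|Z_v|^2+Y_{vv}}{Y_v},
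\]
which vanishes by \eqref{eq-Y}. Our normalization of $\Omega$ implies $\omega_\infty\to0$ as $v\to\infty$. Hence $\omega_\infty=0$, that is,
\begin{equation}\label{eq-omega}
\omega=-\int_\xi^\infty\Big(\frac V{2R}+\frac R{2U}|G_\xi|^2\Big)\,d\xi'.
\end{equation}

\emph{Step 4: the metric in the cusp.} For large $T$, the zone $\mathcal Z$ and the rays of integration in \eqref{eq-omega} which start in it are contained in $\{V\le U^{3/5}\}$. In this region we write
\begin{equation}\label{eq-PQ}
(P,Q)=u^{-1}\big(Z(v)+\Pd(\log u)+\varrho\big).
\end{equation}
By \eqref{eq-Phi}, the remainder is
\begin{align*}
\varrho={}&\ell\big(\sqrt U\arctan\sqrt{V/U}-\sqrt V\big)e_1+\big(\sqrt{U/R}-1\big)\psi\\
&+(\psi_1-\Phi_1-\Pd)+(\Theta_R+\phi).
\end{align*}
The first term is $O(V^{3/2}/U)$, the next two are $O(VU^{s/2-1})$, and the last is $O((V/U)^{\nu/2})$. Therefore $\varrho=O(u^{-\nu/4})$.

Since $Z,\Pd\in\cO(s)$, we obtain $(P,Q)=O(u^{-1}(u^s+v^s))$. Both this and $V/U$ tend to zero uniformly on $\mathcal Z$. By \eqref{eq-collar}, $k$ is a smooth function of $(P,Q)$, $V/U$ and $\omega$. Its linear part in $(P,Q)$ is the corresponding polarization. Furthermore,
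\[
\omega+\frac V{2U}\in\cM^{2-2s},\qquad \frac VU-\frac{v^{2q}}{u^2}\in\cM^{5/4}.
\]
Modulo $\cM^{1+\nu/4}$, the tensor $k$ is therefore the sum of $u^{-1}(Z+\Pd)$ and a term proportional to $v^{2q}/u^2$ which does not depend on the data. The same holds for $k_0$, with $\Pd=\Pu=0$. This proves (ii).

For (iii) we take differences at fixed $(u,v)$. The differences of $\psi$ and of $\Theta_R+\phi$ at fixed $(\xi,\zeta)$ contribute $O(v^{1-a}(V/U)^{\nu/2})$ to $\delta\varrho$, by Steps 1 and 2. The shift $\delta\zeta=O(v^{1-a-q})$ contributes $O(v^{1-a-q}u^{-\nu/4})$. Hence $\delta\varrho=O(v^{1-a}u^{-\nu/4})$. From \eqref{eq-PQ} and \eqref{eq-omega} we get
\[
\delta(P,Q)-u^{-1}\delta\Pu\in\cM^{a+\nu/4},\qquad \delta(V/U),\ \delta\omega\in\cM^{a+1/2}.
\]
The nonlinear terms in $k$ contribute an element of $\cM^{a+1-s}$, and (iii) follows.
\end{proof}

\section{Construction of the Spacetime}\label{sec-construction}

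\subsection{An approximate solution}

Suppose we are given neck metrics, with tensors $k$ as in Proposition \ref{prop-neck}, and a spatial $\gamma\in\cS^{1-s}$ cut off inside $\mathcal Z$. For large $T$ we define
\[
\bar h=\eta+t^2(\chi k+\gamma)
\]
on $\mathcal Z$. Near the boundary of $\mathcal Z$ this agrees with $h_N$. We may therefore join the two cusps adjacent to each torus by the intermediate part of the neck, equipped with $h_N$. The result is a Lorentzian metric $\bar h$ on the product of a half-line with $M$. Its Ricci tensor $\cE$ is supported in $\mathcal Z$, and we regard it as a tensor on $\R\times X$. We also allow the choice $k=k_0$.

\begin{lem}\label{lem-error}
\begin{enumerate}
\item[(i)] If $\cE\in\cS^a$, then $\cB\cE\in\cS^{a+1-s}$.
\item[(ii)] Suppose two choices of $(k,\gamma)$ satisfy $\delta\gamma\in\cS^a$ and $\chi\,\delta k-\sW\in\cM^b$, where $\sW=\sW(\cdot,\cdot)\in\cM^a$ and $b\ge a$. Then
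\[
\delta\cE-\cL(\delta\gamma+\sW)\in\cS^{\min\{b,\,a+1-s\}}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the Bianchi identity for $\bar h$, since $\chi k+\gamma\in\cM^{1-s}$. For $\rho\le1$, part (ii) is Taylor's formula. For $\rho\ge1$ we have $\cL\sW=0$ and
\[
\cE=\ric(\eta+t^2k+t^2\gamma)-\ric(\eta+t^2k).
\]
This is $\cL\gamma$ plus terms which contain a factor $\gamma$ and a further factor $k$ or $\gamma$, possibly differentiated. The difference of these terms for the two choices lies in $\cS^{a+1-s}$.
\end{proof}

\begin{prop}\label{prop-approx}
There are $\Pd$, neck data and $\gamma\in\cS^{1-s}$ for which $\cE\in\cS^\infty$.
\end{prop}

\begin{proof}
Let $\nu_0=\frac12-s$, so that $2(1-s)=1+2\nu_0$. We start from $(k,\gamma)=(k_0,0)$. The error $\cE_0$ is supported in $\frac12\le\rho\le1$ and lies in $\cS^{a_*}$. By Lemmas \ref{lem-error}(i) and \ref{lem-reduce}, there are $\gamma_0\in\cS^{a_*}$ and a TT tensor $F\in\cS^{a_*}$ with $\cE_0+\cL\gamma_0-F\in\cS^{1+2\nu_0}$. Proposition \ref{prop-echo} provides $\Pd$ and $\gamma_1$ with
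\[
\cL\big(\gamma_1+\sW(\Pd,\sN\Pd)\big)=-F.
\]
We fix this $\Pd$. We then choose neck data with $\Pu=\sN\Pd$, which have margin $\nu_0$, and put $\gamma=\gamma_0+\gamma_1$. By Proposition \ref{prop-neck}(ii) and Lemma \ref{lem-error}(ii), the new error lies in $\cS^{1+\nu}$ with $\nu=\nu_0/4$.

Suppose now that we have neck data of margin $\nu$ and $\gamma$ such that $\cE\in\cS^a$ for some $a\ge1+\nu$. Lemmas \ref{lem-error}(i) and \ref{lem-reduce} and Proposition \ref{prop-waves}(i) give $\delta\gamma\in\cS^a$ and $\delta\Pu\in\cO(1-a)$ with
\[
\cE+\cL\big(\delta\gamma+\sW(0,\delta\Pu)\big)\in\cS^{a+1-s}.
\]
We add these to $\gamma$ and $\Pu$, and restore \eqref{eq-Y} with some $\delta Y\in\cO(1-a+q)$. The new neck data have margin $\nu$. By Proposition \ref{prop-neck}(iii) and Lemma \ref{lem-error}(ii), the new error lies in $\cS^{a+\nu/4}$.

Iterating, we obtain corrections of orders $a_j=1+\nu+j\nu/4\to\infty$. By Borel's lemma, that is, by cutting off the $j$th correction before a sufficiently late time, we can form asymptotic sums $\gamma$, $\Pu$ and $Y$. Equation \eqref{eq-Y} then holds to infinite order, and we make it exact by changing $Y$ by an element of $\bigcap_b\cO(b)$. These data differ from those at stage $j$ by terms of order $a_j$. Hence $\cE\in\cS^{a_j}$ for every $j$, again by Proposition \ref{prop-neck}(iii) and Lemma \ref{lem-error}(ii).
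\end{proof}

\subsection{A concave time function}

Given a Lorentzian metric $h$ and a time function $\sT$, we measure tensors with the Riemannian metric obtained from $e^{-2\sT}h$ by reversing the sign of the direction normal to the level sets. We say that $(h,\sT)$ has \emph{bounded geometry} if $|d\sT|$ is bounded below, and if $d\sT$, the curvature of $e^{-2\sT}h$ and all their covariant derivatives are bounded. No bound on the injectivity radius is required.

\begin{lem}\label{lem-time}
The metric $\bar h$ of Proposition \ref{prop-approx} has a time function $\sT\in[\sT_0,\infty)$ with level sets diffeomorphic to $M$ and with the following properties. The pair $(\bar h,\sT)$ has bounded geometry, and the Hessian of $\sT$ is uniformly negative definite. On each compact subset of $X$ we have $\sT-T\to0$ with all derivatives.
\end{lem}

\begin{proof}
For $\eta$, the function $T$ has Hessian $-(dT^2+\mathring g)$. For the double cusp we put $\tau=(\xi+\zeta)/2$, $\sigma=(\xi-\zeta)/2$ and $b=\frac{1+2c}{3+2c}<1$. Then $R=2e^\tau\cosh\sigma$ and
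\[
h_0=\tfrac{1+c}2e^{2T_*}(-d\tau^2+d\sigma^2)+RG_0,\qquad
T_*=\tfrac{3+2c}4\big(\tau-b\log(2\cosh\sigma)\big).
\]
Choose a smooth even convex function $\varphi(\sigma)$ which equals $b|\sigma|$ for large $|\sigma|$ and is constant on the interval where $|\p_\sigma P_0|\ge\frac12$. Let
\[
\sT_N=\tfrac{3+2c}4f,\qquad f=\tau-\varphi(\sigma).
\]
The difference $\sT_N-T_*$ is bounded, as are the derivatives of $T_*$, $f$, $\log R$ and $P_0$. Since $|\varphi'|\le b$, the pair $(h_0,\sT_N)$ has bounded geometry.

Let $L_\pm=\p_\tau\pm\p_\sigma$. The functions $L_\pm T_*$ and $L_\pm f$ are bounded below by a positive constant. For $W=xL_++yL_-$ we have
\[
\nabla^2f(W,W)=-\varphi''(x-y)^2-2x^2(L_+T_*)(L_+f)-2y^2(L_-T_*)(L_-f).
\]
The mixed components of the Hessian vanish. On the directions tangent to the tori its eigenvalues are
\[
\tfrac12\langle\nabla f,\nabla(\log R\pm P_0)\rangle
=-\frac{1+\varphi'\,(\tanh\sigma\pm\p_\sigma P_0)}{(1+c)e^{2T_*}},
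\]
and the numerator is at least $\frac12$. So the Hessian of $\sT_N$ is uniformly negative definite.

On the part of the neck which is used, $\uR$ is bounded below by a positive power of $e^{\sT_N}$. By Proposition \ref{prop-neck}, $\bar h$ therefore approaches $\eta$ for $\rho\le2$ and $h_0$ for $\rho\ge1$, with all derivatives. In the overlap,
\[
\sT_N=\tfrac12\log\big(u\,Y(v)^{1/2q}\big)=T+O(t^{-\epsilon})
\]
for some $\epsilon>0$. We obtain $\sT$ by interpolating between $T$ and $\sT_N$ in $1\le\rho\le2$ and taking $\sT_0$ large.
\end{proof}

\subsection{The exact solution}

\begin{thm}\label{thm-exist}
Let $M$ be glued from hyperbolic pieces. After increasing $\sT_0$, there is a smooth Ricci flat metric $h$ on $[\sT_0,\infty)\times M$ such that $e^{-2\sT}(h-\bar h)$ and all its derivatives are $O(e^{-N\sT})$ for every $N$. This spacetime is globally hyperbolic and future causally geodesically complete.
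\end{thm}

\begin{proof}
Let $W^\lambda=h^{\mu\nu}(\Gamma(h)-\Gamma(\bar h))^\lambda_{\mu\nu}$, and consider the reduced equations
\[
\ric(h)-\tfrac12\operatorname{Lie}_Wh=0 .
\]
They form a quasilinear wave system for $k=e^{-2\sT}(h-\bar h)$. Its coefficients are bounded with all derivatives, by Lemma \ref{lem-time}. Its inhomogeneous term $\ric(\bar h)$ is $O(e^{-N\sT})$ with all derivatives, by Proposition \ref{prop-approx}.

Let $E_l(\sT)$ be the sum of the $L^2$ norms over a level set of the derivatives of $k$ of order at most $l$. The rescaled metrics on the level sets change at a bounded rate, so their volumes and Sobolev constants are $O(e^{C_0\sT})$ for some $C_0$. We solve backwards from $\sT=j$ with vanishing Cauchy data. As long as $E_5\le e^{-(C_0+1)\sT}$, the $C^3$ norm of $k$ is small, and the standard energy inequality gives
\begin{equation}\label{eq-energy}
E_l(\sT)\le C_l\int_\sT^jE_l\,d\sT'+C_{l,N}e^{-N\sT}
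\end{equation}
for $l=5$, with constants independent of $j$. For $N>C_l$, Gr\"onwall's inequality yields $E_l\le Ce^{-N\sT}$. If $\sT_0$ is large, this improves the assumption on $E_5$, so the solution exists on $[\sT_0,j]$ for every $j$.

For $l>5$ we argue by induction. In each term of the commuted equation, all factors except the one of highest order are bounded pointwise by $Ce^{C_0\sT}E_{l-1}$, which is bounded. So \eqref{eq-energy} and the resulting decay hold for all $l$. A subsequence converges as $j\to\infty$ to a smooth solution with the stated decay.

By the Bianchi identity, $\Box_hW+\ric(h)W=0$. The energy of $W$ therefore changes at most at a fixed exponential rate. It also decays faster than every exponential, so $W=0$ and $\ric(h)=0$.

After increasing $\sT_0$ again, Lemma \ref{lem-time} holds for $h$. The level sets of $\sT$ are compact and spacelike. Hence they are Cauchy surfaces, and $\sT\to\infty$ along every future inextendible causal curve. Along a geodesic, $\sT$ is a concave function of the affine parameter, so it cannot tend to infinity on a bounded interval. This proves completeness.
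\end{proof}

\section{Convergence of the Reduced Hamiltonian}\label{sec-cmc}

From now on $t$ denotes the CMC time. By the \emph{expansion} of a spacelike hypersurface we mean the divergence of its future unit normal, which is minus its mean curvature.

We use the following results of Gerhardt \cite{Ger} and Bartnik \cite[Theorems 3.1 and 4.1]{Bar}. Suppose a compact Cauchy surface has expansion greater than a constant $\theta$, and a later one has expansion less than $\theta$. Then there is a smooth Cauchy surface of constant expansion $\theta$ between them. The hyperbolic angle between its normal and that of the level sets of a time function is bounded. The bound depends only on $\theta$, on the oscillation of the time function, and on pointwise bounds for the Ricci tensor and for the lapse and second fundamental form of the level sets, with their derivatives.

\begin{thm}\label{thm-geom}
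The future of some Cauchy surface in the spacetime of Theorem \ref{thm-exist} is foliated by hypersurfaces $\Sigma_t$, $t>t_0$, of mean curvature $-3/t$. Let $g(t)$ be the induced metrics multiplied by $t^{-2}$.
\begin{enumerate}
\item[(i)] The spacetime curvature, measured in frames adapted to $\Sigma_t$, is $O(t^{-2})$. Its maximum on $\Sigma_t$ is at least $C^{-1}t^{-2}$.
\item[(ii)] The metrics $g(t)$ converge smoothly to $\mathring g$ on compact subsets of $X$.
\item[(iii)] Given $\rho_1\geq2$, the complement of $\{\rho\le\rho_1\}$ in $(\Sigma_t,g(t))$ has volume at most $Ce^{-2\rho_1}$ for large $t$, and it is fibred by tori of diameter at most $Ce^{-\rho_1}$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{lem-time}, the level sets of $\sT$ have expansion between $C^{-1}e^{-\sT}$ and $Ce^{-\sT}$. For a fixed large $r$, the level sets $\sT=\log t\pm r$ are therefore barriers for the expansion $3/t$. This gives $\Sigma_t$ for all large $t$. In a vacuum spacetime, compact CMC Cauchy surfaces of nonzero mean curvature are unique, and they depend smoothly on the mean curvature with positive lapse. So the $\Sigma_t$ form a foliation.

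We write $\Sigma_t$ as a graph $\sT=\log t+f_t$ along the gradient lines of $\sT$, with $|f_t|\le r$. The gradient estimate applied to $t^{-2}h$ shows that the graphs are uniformly spacelike. Elliptic estimates in exponential charts, which do not involve the injectivity radius, then bound all derivatives of $f_t$. This gives the upper bound in (i).

In the double cusp, the planes tangent to the tori have sectional curvature $\frac14(|\nabla P_0|^2-|\nabla\log R|^2)$. At $\sigma=0$ this is a positive multiple of $e^{-2\sT}$, since $\nabla R$ is timelike and $\nabla P_0$ is spacelike or zero. This gives the lower bound in (i).

Every sequence $t\to\infty$ has a subsequence along which $f_t$ converges smoothly on compact subsets of $X$. The limit $f$ is bounded with bounded derivatives. Its graph $T=f$ is uniformly spacelike and has expansion $3$ with respect to $\eta$. The level set $T=T_1$ of $\eta$ has expansion $3e^{-T_1}$. The Omori--Yau maximum principle on $(X,\mathring g)$ therefore gives
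\[
3\le3e^{-\sup f},\qquad 3\ge3e^{-\inf f}.
\]
Hence $f=0$, which proves (ii).

The metric $g(t)$ is uniformly equivalent to the rescaled metric on $\{\sT=\log t\}$. On this level set the tori in a neck have area comparable to $t^{-2}R$, and their conformal classes stay in a compact set. Along the level set,
\[
\log R=\varphi(\sigma)+\log\cosh\sigma+\text{const}.
\]
So the area decreases exponentially from both ends of the neck towards the middle. At $\rho=\rho_1$ it is comparable to $e^{-2\rho_1}$, and (iii) follows.
\end{proof}

\begin{thm}\label{thm-ham}
Along the foliation of Theorem \ref{thm-geom}, the reduced Hamiltonian is strictly decreasing and
\[
\lim_{t\to\infty}\mathcal H_{red}=\vol(X,\mathring g).
\]
This number is the infimum of $\mathcal H_{red}$ over all expanding CMC vacuum initial data on $M$, and it is not attained.
\end{thm}

\begin{proof}
The limit follows from parts (ii) and (iii) of Theorem \ref{thm-geom} by letting $\rho_1\to\infty$. It is the infimum by (H2).

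The tori are incompressible, so $\pi_1(M)$ contains $\mathbb Z^2$ and $M$ has no hyperbolic metric. By (H1), the reduced Hamiltonian is then strictly decreasing along every CMC evolution on $M$. In particular, no initial data can attain the infimum.
\end{proof}

\begin{rem}
The theorems apply to the double of any hyperbolic knot complement, and to the homology spheres obtained by splicing two hyperbolic knots. For a double we have $\ell=0$, and the neck is modelled on the Kasner solution with exponents $(-\frac13,\frac23,\frac23)$. In general the model is determined by the distance between the two cusp shapes in $\mathcal T$.
\end{rem}

\end{document}
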